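# Deterministic Parallel Matching in General Graphs: Augmenting Paths in NC² and Maximum Matching in Õ(√n) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic parallel algorithm that finds a maximum matching in any $n$-vertex graph in time $\sqrt n\,\mathrm{polylog}\,n$ with polynomially many processors. To our knowledge, no bound $O(n^{1-\varepsilon})$ was known. We also show that a minimum-weight perfect matching can be verified, and re-optimized after deleting two vertices, in $\mathsf{NC}^2$, even for weights written in binary. Consequently, in general graphs, testing for a unique perfect matching, finding a shortest augmenting path, and testing whether a matching is maximum are all in $\mathsf{NC}^2$. We do not prove that general matching is in $\mathsf{NC}$.

## 1. Introduction

Throughout, "parallel time" refers to a deterministic PRAM with polynomially many processors. We make no attempt to optimize the polynomial.

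### Previous results

Matching is in randomized $\mathsf{NC}$ [KUW, MVV]. Whether it is in $\mathsf{NC}$ has been open since the 1980s. Anari and Vazirani [AV] reduced the search problem to a weighted decision problem, for polynomially bounded weights.

For **bipartite graphs**, Goldberg, Plotkin and Vaidya [GPV] obtained parallel time $\tilde O(n^{2/3})$ in 1988. Fenner, Gurjar and Thierauf [FGT] placed the problem in quasi-$\mathsf{NC}$. In 2026, Chatterjee, Ghosh, Gurjar, Raj and Thierauf [CGGRT] placed it in $\mathsf{NC}$; see also [KS].

For **general graphs**, the best derandomization is the quasi-$\mathsf{NC}$ algorithm of Svensson and Tarnawski [ST], which uses superpolynomially many processors. With polynomially many processors, $\mathsf{NC}$ algorithms are known for special classes such as planar graphs [AV2, San], and for $(1-\varepsilon)$-approximation with fixed $\varepsilon$ [FGHP]. The recent almost-linear-time algorithm [OAI] is sequential and randomized. To our knowledge, the following questions were open:

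1. Can a maximum matching be found in parallel time $O(n^{1-\varepsilon})$ for some $\varepsilon>0$?
2. Can even one augmenting path be found in $\mathsf{NC}$?
3. Can uniqueness of a perfect matching be tested in $\mathsf{NC}$? The bipartite case was settled in 1985 by Kozen, Vazirani and Vazirani [KVV].

### New results

We answer all three questions affirmatively. Let $\nu$ be the size of a maximum matching.

**Theorem 1.** A maximum matching in an arbitrary graph can be found in parallel time $(1+\sqrt{\nu})\,\mathrm{polylog}\,n$. A matching of size at least $(1-\varepsilon)\nu$ can be found in parallel time $\varepsilon^{-1}\mathrm{polylog}\,n$. Given any vertex set $Z$ such that $G-Z$ is bipartite, a maximum matching can be found in parallel time $(1+\sqrt{|Z|})\,\mathrm{polylog}\,n$.

**Theorem 2.** There is an $\mathsf{NC}^2$ algorithm that takes a graph $G$, integer edge weights written in binary, and a perfect matching $M$, and does the following.

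- If $M$ does not have minimum weight, it outputs a lighter perfect matching.
- Otherwise, for every two vertices $s\ne t$, it outputs a minimum-weight perfect matching of $G-s-t$, or reports that none exists.

**Corollary 3.** The following problems on general undirected graphs are in $\mathsf{NC}^2$, with all weights in binary.

- **(a)** Decide whether a graph has exactly one perfect matching.
- **(b)** Given a matching and nonnegative costs on the other edges, find a cheapest augmenting path. Also find, for each vertex, a cheapest even alternating path to it from an exposed vertex.
- **(c)** Decide whether a given matching is maximum. If it is, compute the Gallai–Edmonds decomposition.
- **(d)** Detect a negative cycle. If there is none, find shortest simple paths, with negative edges allowed.
- **(e)** For nonnegative weights, find shortest simple $s$–$t$ paths with an odd, and with an even, number of edges.

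The algorithms of [MVV, ST, AV] need polynomially bounded weights. For binary weights we do not know of even a randomized predecessor of Theorem 2.

Theorem 1 uses [CGGRT] as a black box. Theorem 2 and Corollary 3 do not use it.

### Method

Subpaths of a shortest alternating path need not be shortest, so the usual doubling argument fails. We show that the obstructions form an outerplanar graph. This allows a dynamic program of logarithmic depth over systems of boundedly many paths (Section 3). Divide and conquer along a laminar family of tight odd sets is inspired by [ST].

We then run each Hopcroft–Karp phase [HK] in $\mathsf{NC}$. A phase reduces to matroid parity in a gammoid (Section 5). Bipartite matching gives a rank oracle for this matroid, but no explicit representation. We derandomize a sampling algorithm for matroid parity using only the *existence* of a real representation (Section 4).

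## 2. Results used

Input graphs are simple. We write $\delta(S)$ for the edges with exactly one end in $S$, $E(S)$ for the edges with both ends in $S$, and $V(F)$ for the endpoints of an edge set $F$.

**Fact A (Edmonds [Edm]; see [Sch, Chapters 25–26]).** Let a weighted multigraph have a perfect matching. There are a laminar family $\mathcal L$ of odd vertex sets, containing all singletons, and reals $\pi_S$ for $S\in\mathcal L$, with $\pi_S>0$ when $|S|>1$, such that
$$w(e)\ge\sum_{S\in\mathcal L:\ e\in\delta(S)}\pi_S\qquad\text{for every edge }e.$$
Every minimum-weight perfect matching uses only edges for which equality holds, and has exactly one edge in $\delta(S)$ for each $S\in\mathcal L$.

**Fact B (Bodlaender [Bod]).** An $n$-vertex graph of treewidth $k$ has a rooted binary tree decomposition of depth $O(\log n)$ and width at most $3k+2$. Outerplanar graphs have treewidth at most 2, so bags of size at most 9 suffice for them.

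**Fact C ([CGGRT]).** A maximum bipartite matching can be found in $\mathsf{NC}$. By the standard reduction, so can a maximum family of vertex-disjoint paths between two vertex sets of a digraph.

**Fact D (gammoids [Mas, Lin]).** Fix a digraph and a set of sources. Call a vertex set $X$ independent if there are $|X|$ vertex-disjoint paths, possibly of length zero, from sources to $X$. These sets form a matroid representable over $\mathbb R$.

**Fact E (Brascamp–Lieb scaling [BCCT, GGOW]).** Let $(L_e)$ be a finite family of subspaces of a finite-dimensional real space $U$, and let $\theta>0$. Suppose that $\sum_e\dim(L_e\cap F)\le\theta\dim F$ for every subspace $F$, with equality for $F=U$. Then there is an inner product on $U$ for which the orthogonal projections $\Pi_e$ onto $L_e$ satisfy
$$\tfrac{\theta}{2}I\preceq\sum_e\Pi_e\preceq2\theta I.$$

**Fact F (matrix expander Chernoff bound [GLSS]).** Let $\sigma_1,\dots,\sigma_K$ be a stationary random walk on a regular graph with absolute spectral gap $\gamma$. Let $f$ map the vertices to symmetric $d\times d$ matrices of norm at most 1, with mean zero. For $0<\eta<1$,
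$$\Pr\Big[\lambda_{\min}\Big(\tfrac1K\sum_j f(\sigma_j)\Big)\le-\eta\Big]\le d^2e^{-\Omega(\gamma\eta^2K)}.$$
We apply this to the explicit Margulis–Gabber–Galil graphs on $\mathbb Z_q^2$, which have constant degree and constant gap [GG].

We also use the standard invariants of Edmonds' weighted search, stated in Section 5.1.

## 3. Re-optimization in NC²

### 3.1 The algorithm

Assume first that $M$ has minimum weight. Number the edges outside $M$ as $e_1,\dots,e_m$. Multiply all weights by $2^{m+1}$, and then add $2^i$ to the weight of $e_i$. Call the new weights $w$.

Every optimum for $w$ is an optimum for the original weights. A matching with a given vertex set is determined by its edges outside $M$, so distinct perfect matchings of $G-X$ have distinct weights. Thus each $G-X$ has at most one optimum, and $M$ is the unique optimum of $G$.

We keep a table $T[X]$, indexed by the vertex sets $X$ with $|X|\le20$. Each entry is either undefined or a perfect matching of $G-X$. Initially $T[\emptyset]=M$, and all other entries are undefined.

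**One round.** In parallel, consider every index $X$, every two defined entries $T[X_1],T[X_2]$, and every set $A$ of at most 18 edges. Form
$$F=(T[X_1]\cup T[X_2]\cup A)\setminus M,\qquad N=F\cup\{e\in M:\ e\cap(X\cup V(F))=\emptyset\}.$$
If $N$ is a perfect matching of $G-X$, it is a *candidate* for $X$. Replace $T[X]$ by its lightest candidate, if it has one.

The old entry is itself a candidate, so entries never get worse. There are polynomially many candidates, and forming, weighing and comparing them is in $\mathsf{NC}^1$. Hence $O(\log n)$ rounds are in $\mathsf{NC}^2$.

**Proposition 4.** If $G-s-t$ has a perfect matching, then after $O(\log n)$ rounds $T[\{s,t\}]$ is its optimum.

### 3.2 Proof of Proposition 4

Let $N$ be that optimum. The set $M\triangle N$ contains no cycle: switching $M$ along such a cycle would increase its weight, so switching $N$ along it would decrease the weight of $N$. Therefore $P=M\triangle N$ is an alternating $s$–$t$ path whose first and last edges are in $M$. If $P$ is a single edge, then $N$ is found in the first round. Assume it is longer.

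For the analysis, add a new edge $g=st$ of weight $w(M)-w(N)$. In $G+g$, both $M$ and $N+g$ are minimum-weight perfect matchings. Their symmetric difference is the cycle $C=P+g$. Take $(\mathcal L,\pi)$ from Fact A for $G+g$.

Each of the two matchings crosses each $S\in\mathcal L$ exactly once. So $C\cap\delta(S)$ is either empty or consists of one edge $m_S\in M$ and one edge $f_S\notin M$.

Define a graph $H$ whose **vertices are the edges of $P$**. Join $m_S$ to $f_S$ whenever these are defined and $f_S\ne g$. Since $\mathcal L$ contains all singletons, consecutive edges of $P$ are adjacent in $H$.

**Lemma 5.** $H$ is outerplanar.

*Proof.* Place the edges of $C$ on a circle in cyclic order, and draw each edge of $H$ as a chord. The set $S\cap V(C)$ is one of the two arcs of $C$ between $m_S$ and $f_S$. If the chords of $S$ and $S'$ crossed, these arcs would intersect with neither containing the other. This contradicts laminarity. ∎

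For $W\subseteq E(P)$, put $F_W=W\setminus M$, and let $M_W\subseteq M$ be the set of neighbors of $F_W$ in $H$. Both $M$-edges next to an edge of $F_W$ lie in $M_W$, so $V(F_W)\subseteq V(M_W)$. Define
$$X_W=V(M_W)\setminus V(F_W),\qquad N_W=(M\setminus M_W)\cup F_W .$$
Then $N_W$ is a perfect matching of $G-X_W$. It is exactly the matching that the algorithm forms from $X=X_W$ and $F=F_W$.

**Lemma 6.** For every $W\subseteq E(P)$, the matching $N_W$ is the optimum of $G-X_W$.

*Proof.* Let $\epsilon_S\in\{0,1\}$ be the parity of $|S\setminus X_W|$. For any perfect matching $N'$ of $G-X_W$, the number $|N'\cap\delta(S)|$ has parity $\epsilon_S$. It equals $\epsilon_S$ if $S$ is a singleton. Hence
$$w(N')\ge\sum_S\pi_S\,|N'\cap\delta(S)|\ge\sum_S\pi_S\,\epsilon_S. \tag{1}$$

For $N'=N_W$ the first inequality is an equality, because $N_W\subseteq M\cup N$. The matching $N_W$ could cross $S$ twice only by containing both $m_S$ and $f_S$. But $f_S\in F_W$ implies $m_S\in M_W$. So $N_W$ crosses each $S$ at most once, and the second inequality is an equality too. ∎

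Take a tree decomposition of $H$ as in Fact B, and add a new root with an empty bag. Let $B_i$ be the bag at node $i$. Let $W_i$ consist of the vertices of $H$ that occur in bags below $i$ but not in $B_i$. By the definition of a tree decomposition:

- all neighbors of $W_i$ in $H$ lie in $W_i\cup B_i$;
- $W_i$ is the union of the sets $W_j$ of its children and at most 18 elements of their bags.

**Lemma 7.** $|X_{W_i}|\le20$ for every $i$.

*Proof.* Let $v\in X_{W_i}\setminus\{s,t\}$, and let $e\in M$ and $f\notin M$ be the two edges of $P$ at $v$. Then $e\in M_{W_i}\subseteq W_i\cup B_i$ and $f\notin W_i$. If $e\in W_i$, then its neighbor $f$ lies in $B_i$. Otherwise $e\in B_i$. In both cases $v$ is an endpoint of one of the at most nine edges in $B_i$. ∎

We claim that if $i$ has height $h$, then $T[X_{W_i}]=N_{W_i}$ from round $h$ on. At a leaf, $W_i=\emptyset$ and $N_{W_i}=M$. At an internal node, $N_{W_i}$ is a candidate formed from the entries of the children and at most 18 further edges. Lemma 7 shows that its index is in the table, and Lemma 6 shows that it is chosen.

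At the root, $W_i=E(P)$, so $X_{W_i}=\{s,t\}$ and $N_{W_i}=N$. This proves Proposition 4. ∎

### 3.3 Proof of Theorem 2

It remains to handle the case in which $M$ may not be optimal. Order the edges of $M$. Let $M_i$ consist of the first $i$ of them, and let $G_i=G[V(M_i)]$. Run the table algorithm on all pairs $(G_i,M_i)$ in parallel. Whether or not $M_i$ is optimal, every defined entry is a valid matching.

Suppose $M$ is not optimal. Let $i$ be least such that $M_i$ is not optimal in $G_i$, and let $uv$ be the $i$-th edge of $M$. A lighter perfect matching of $G_i$ cannot contain $uv$, by the choice of $i$. So it consists of two edges $ua,vb$ and a perfect matching of $G_{i-1}-a-b$.

Since $M_{i-1}$ is optimal, Proposition 4 supplies an optimum of $G_{i-1}-a-b$. Trying all $i,a,b$, and completing with $M\setminus M_i$, therefore finds a perfect matching lighter than $M$. If none is found, then $M$ is optimal and Proposition 4 applies to $G$. ∎

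### 3.4 Proof of Corollary 3

**(a)** Let $A$ be a skew-symmetric matrix with entries $\pm1$ on the edges and $0$ elsewhere. Compute
$$M=\{uv\in E:\ \det A[V\setminus\{u,v\}]\ne0\}.$$
Determinants are in $\mathsf{NC}^2$.

Suppose $G$ has a unique perfect matching. For an edge $uv$, the Pfaffian of $A[V\setminus\{u,v\}]$ has exactly one nonzero term if $uv$ is in that matching, and none otherwise. So $M$ is that matching.

We therefore reject if $M$ is not a perfect matching. Otherwise we use Theorem 2, with zero weights, to check that $G-u-v$ has no perfect matching for every edge $uv\notin M$.

**(b)** Attach a new leaf $r^*$ to every exposed vertex $r$, and add $rr^*$ to the matching. Give all matching edges weight zero. The resulting perfect matching $M^*$ has minimum weight.

Delete $r^*$ and one more vertex $t$, and compute an optimum. Its symmetric difference with $M^*$ contains a cheapest alternating $r^*$–$t$ path that starts and ends with edges of $M^*$. Taking $t$ to be another new leaf gives the augmenting paths. Taking $t$ to be an original vertex gives the even alternating paths from $r$.

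**(c)** A matching is maximum exactly when it has no augmenting path. In that case, the Gallai–Edmonds decomposition is determined by the set of vertices reachable from exposed vertices by even alternating paths. Apply (b).

**(d)** Replace each vertex $v$ by a matched edge $v_1v_2$, and each edge $e=uv$ by a matched edge $e_ue_v$, all of weight zero. Join $e_u$ to $u_1,u_2$ and $e_v$ to $v_1,v_2$ by edges of weight $w(e)$.

Perfect matchings correspond, at twice the weight, to unions of vertex-disjoint cycles. After deleting $s_1$ and $t_1$, they correspond to an $s$–$t$ path together with disjoint cycles. Apply Theorem 2.

**(e)** Take two copies of $G$, and match each vertex $v$ to its copy $v'$ at weight zero. Alternating paths correspond to simple paths of $G$ whose edges alternate between the copies. Delete $s',t'$ for odd paths, or $s',t$ for even paths, and apply Theorem 2. ∎

## 4. Deterministic matroid parity from a rank oracle

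Let $L_1,\dots,L_m$, with $m\ge2$, be subspaces of dimension at most 2 in a real vector space. We call them *lines*. They are accessible only through the oracle
$$r(J)=\dim\sum_{e\in J}L_e.$$
Call $J$ *free* if $r(J)=2|J|$. Let $\mu$ be the largest size of a free set.

**Theorem 8.** A deterministic $\mathsf{NC}$ algorithm with oracle access to $r$ finds a free set of size $\Omega(\mu/\log^2m)$.

### 4.1 The algorithm

For a set $J$, let $I(J)$ consist of those $e\in J$ that increase the rank by 2 when $J$ is scanned in index order. The set $I(J)$ is free, and it can be computed by querying all prefixes in parallel.

Let $K=\lceil C\log m\rceil$ for a sufficiently large constant $C$, and let $R=\lfloor\log_2m\rfloor+1$. For every $s\in\{1,\dots,m\}$ in parallel, start with $W=\emptyset$ and repeat the following steps $R$ times.

1. Let $\Lambda=\{e:\ r(W\cup\{e\})=r(W)+2\}$ be the set of *live* lines. Stop if $|\Lambda|<s$.
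2. Choose a prime $q$ with $|\Lambda|\le q\le2|\Lambda|$, and label the live lines by distinct residues $x_e\in\mathbb Z_q$. For each $\sigma=(\alpha,\beta)\in\mathbb Z_q^2$, put
$$J_\sigma=\{e\in\Lambda:\ (\alpha x_e+\beta\bmod q)<s\},$$
and record $I(J_\sigma)$.
3. Enumerate all walks $\sigma_1,\dots,\sigma_K$ in the expander on $\mathbb Z_q^2$. Among the unions $J_{\sigma_1}\cup\dots\cup J_{\sigma_K}$ of size at most $4Ks$, add to $W$ one that leaves the fewest live lines.

Output the largest set among the recorded sets and the free singletons.

There are $q^2\,2^{O(K)}=m^{O(1)}$ walks, so this is an $\mathsf{NC}$ oracle algorithm. For uniform $\sigma$, the events $e\in J_\sigma$ are pairwise independent, each with probability $p=s/q$. Also
$$s/2\le p|\Lambda|\le s.$$
By Markov's inequality, at least three quarters of the walks satisfy the size bound in step 3.

### 4.2 Analysis

The proof of the next lemma bounds ranks by scaling and taking traces. This idea is familiar from Forster [For] and from Barak, Dvir, Wigderson and Yehudayoff [BDWY]. The algorithm never computes the scaling.

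**Lemma 9.** In each completed iteration, either a recorded set has size at least $s/8$, or at least half of the live lines cease to be live.

*Proof.* Work modulo $\sum_{e\in W}L_e$, in the space $U$ spanned by the live lines. Every live line has dimension 2 there. For a subspace $F\subseteq U$, put
$$h(F)=\sum_{e\in\Lambda}\dim(L_e\cap F).$$

**A filtration.** We use the Harder–Narasimhan construction. Build $0=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_k=U$ by choosing each $F_i\supsetneq F_{i-1}$ to maximize
$$\theta_i=\frac{h(F_i)-h(F_{i-1})}{\dim F_i-\dim F_{i-1}}.$$
Maximality gives $\theta_1\ge\theta_2\ge\cdots$. All $\theta_i$ are positive because the lines span $U$.

For a subspace $Y\subseteq U$, let $Y^{(i)}$ be the image of $Y\cap F_i$ in $F_i/F_{i-1}$. For every $j$,
$$\dim(Y\cap F_j)=\sum_{i\le j}\dim Y^{(i)},\qquad \dim\big((Y+F_j)/F_j\big)=\sum_{i>j}\dim Y^{(i)}. \tag{2}$$

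If $F_{i-1}\subseteq F\subseteq F_i$, then
$$\sum_e\dim\big(L_e^{(i)}\cap(F/F_{i-1})\big)=h(F)-h(F_{i-1})\le\theta_i\dim(F/F_{i-1}),$$
with equality for $F=F_i$. By Fact E, we can give $F_i/F_{i-1}$ an inner product in which the projections $\Pi_{e,i}$ onto $L_e^{(i)}$ satisfy
$$\tfrac{\theta_i}{2}I\preceq\sum_{e\in\Lambda}\Pi_{e,i}\preceq2\theta_iI. \tag{3}$$

Put
$$Y_\sigma=\sum_{e\in J_\sigma}L_e,\qquad A_{\sigma,i}=\sum_{e\in J_\sigma}\Pi_{e,i}.$$
The image of $A_{\sigma,i}$ is contained in $Y_\sigma^{(i)}$.

Let $j$ be the last index with $p\theta_j>1/16$, or $j=0$ if there is none. We distinguish two cases.

**Case 1: at least half of the live lines meet $F_j$ only in $0$.**

Fix $i>j$ and write $A=A_{\sigma,i}$. Since $2x-x^2\le1$, with value $0$ at $x=0$,
$$\operatorname{rank}A\ge\operatorname{tr}(2A-A^2)=\sum_{e\in J_\sigma}\dim L_e^{(i)}-\sum_{\substack{e,f\in J_\sigma\\ e\ne f}}\operatorname{tr}(\Pi_{e,i}\Pi_{f,i}).$$
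By pairwise independence and (3), the expectation of the last sum is at most
$$2\theta_ip^2\sum_{e\in\Lambda}\dim L_e^{(i)}\le\frac p8\sum_{e\in\Lambda}\dim L_e^{(i)}.$$

Let $d_e\le2$ be the dimension of $L_e$ modulo $F_j$, and define
$$\Delta_\sigma=\sum_{e\in J_\sigma}d_e-\dim\big((Y_\sigma+F_j)/F_j\big).$$
Summing the preceding bounds over $i>j$ and using (2) gives $\mathbb E\,\Delta_\sigma\le p|\Lambda|/4$.

Now scan $J_\sigma$ modulo $F_j$. Line $e$ increases the rank by at most $d_e$, and the total shortfall is $\Delta_\sigma$. So all but at most $\Delta_\sigma$ of the sampled lines with $d_e=2$ increase the rank by 2. Such a line also increases the rank by 2 in the original space, and so lies in $I(J_\sigma)$. Hence
$$\mathbb E\,|I(J_\sigma)|\ge\frac{p|\Lambda|}2-\frac{p|\Lambda|}4\ge\frac s8.$$

**Case 2: more than half of the live lines meet $F_j$ nontrivially.**

Fix $i\le j$, and write $A=A_{\sigma,i}$ and $b=p\theta_i>1/16$. By pairwise independence and (3),
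$$\mathbb EA\succeq\tfrac b2I,\qquad \mathbb E[A^2]=(\mathbb EA)^2+(1-p)\,\mathbb EA\preceq(4b^2+2b)I\preceq36b^2I.$$
Let $Q_{\sigma,i}$ be the orthogonal projection onto the image of $A$. Comparing eigenvalues shows that $Q_{\sigma,i}\succeq2tA-t^2A^2$ for every real $t$. Taking $t=1/(72b)$ gives
$$\mathbb E\,Q_{\sigma,i}\succeq I/144.$$

Apply Fact F to $Q_{\sigma,i}-\mathbb EQ_{\sigma,i}$ with $\eta=1/288$, and take a union bound over $i\le j$. The dimensions of these spaces sum to at most $2m$. So for $C$ large enough, at least three quarters of the walks make $Q_{\sigma_1,i}+\dots+Q_{\sigma_K,i}$ positive definite for every $i\le j$. Choose one of these walks that also satisfies the size bound.

For this walk, $Y=Y_{\sigma_1}+\dots+Y_{\sigma_K}$ satisfies $Y^{(i)}=F_i/F_{i-1}$ for every $i\le j$. By (2), $Y\supseteq F_j$. After the lines sampled by the walk are added to $W$, no line that meets $F_j$ nontrivially is live. Step 3 does at least as well. ∎

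*Proof of Theorem 8.* Let $s=\lfloor\mu/(16KR)\rfloor$. If $s=0$, a free singleton suffices, or the empty set if $\mu=0$. Otherwise consider the run with this $s$. Throughout that run,
$$r(W)\le8KRs\le\mu/2.$$

Fix a free set of size $\mu$. Each of its lines that is not live contains a nonzero vector of $\sum_{e\in W}L_e$. These vectors are linearly independent, so there are at most $r(W)$ such lines. Hence at least $\mu/2\ge s$ lines are always live, and all $R$ iterations are completed.

Since $2^R>m$, the number of live lines cannot halve in every iteration. By Lemma 9, some recorded set has size at least $s/8=\Omega(\mu/\log^2m)$. ∎

## 5. Maximum matching

Fix a set $Z$ such that $G-Z$ is bipartite, and properly color $G-Z$ red and blue. Give each edge the *length*
$$a(e)=|e\cap Z|.$$

For a matching $M$ that is not maximum, let $\ell(M)$ be the least total length of an augmenting path. Let $\mu(M)$ be the largest number of vertex-disjoint augmenting paths of that length.

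**Proposition 10.** Given such a matching $M$, one can find in $\mathsf{NC}$ a nonempty family of $\Omega(\mu(M)/\log^2n)$ vertex-disjoint augmenting paths of length $\ell(M)$.

To prove this, we first move all length onto the edges outside $M$. Let $a_v$ be the length of the matching edge at $v$, or $0$ if $v$ is exposed. Define costs
$$c(uv)=\begin{cases}0,&uv\in M,\\ a(uv)+(a_u+a_v)/2,&uv\notin M.\end{cases}$$
Every augmenting path $P$ satisfies $c(P)=a(P)$.

Let $d(v)$ be the least cost of an even alternating path from an exposed vertex to $v$, or $\infty$ if there is none. By Corollary 3(b), we can compute $\ell=\ell(M)$ and all $d(v)$ in $\mathsf{NC}$.

### 5.1 Recovering the state of Edmonds' search

We recall Edmonds' weighted search [Edm], which Gabow [Gab] used to find shortest augmenting paths. The search serves only for the analysis. Our algorithm recovers its final state from the distances $d$, in the spirit of [CGS].

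The search maintains vertex values $y$ and nonnegative values $z_B$ on odd sets, all initially zero. The *slack* of an edge is
$$\operatorname{sl}(uv)=c(uv)+\sum_{B\supseteq\{u,v\}}z_B-y(u)-y(v),$$
and an edge is *tight* if its slack is zero.

Each vertex is *unreached*, *inner* or *outer*. The outer vertices are partitioned into *nodes*, which are single vertices or blossoms. Initially each exposed vertex is a node and the root of an alternating tree, and all other vertices are unreached.

As time $\lambda$ advances, $y$ increases at rate 1 on outer vertices and decreases at rate 1 on inner vertices. The value $z_B$ increases at rate 2 for each current node $B$ with $|B|>1$. Tight edges trigger three kinds of event.

- If the edge joins an outer vertex to an unreached vertex $v$, then $v$ becomes inner and its mate becomes a new node.
- If it joins two nodes of the same tree, the resulting odd cycle is merged into one node.
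- If it joins nodes of different trees, the search stops.

The standard invariants are as follows.

1. All slacks are nonnegative. The edges of $M$ and the edges used in events are tight, and they connect each node internally. Exposed vertices have $y=\lambda$, and unreached vertices have $y=0$.
2. Every current or former node $B$ contains $(|B|-1)/2$ edges of $M$. The remaining vertex of a current node, its *base*, is exposed or matched to an inner vertex. Every inner vertex is matched to a base.
3. For each vertex $v$ in a node with base $b$, there is an even alternating path $P_v$ from the root to $v$, within its tree, of cost $\lambda-y(v)$. It consists of $P_b$ followed by a path inside the node.

If the search stops at time $\lambda$, invariant 3 gives an augmenting path of cost $2\lambda$. So it does not stop before time $\ell/2$.

**Freeze the search at $\lambda=\ell/2$, before processing any event at that time.** Every processed event took place strictly earlier. Hence every inner vertex has $y<0$, and every node $B$ with $|B|>1$ has $z_B>0$.

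Let $P$ be an alternating path such that $N=M\triangle P$ is a matching. Summing slacks over $N$ and over $M$, and subtracting, gives
$$c(P)=y(V(N))-y(V(M))+\operatorname{sl}(N)+\sum_Bz_B\Big(\frac{|B|-1}2-|N\cap E(B)|\Big). \tag{4}$$
The last two terms are nonnegative. Therefore $d(v)\ge\lambda-y(v)$ for every vertex $v$. By invariant 3, equality holds when $v$ is outer.

**Lemma 11.** The inner vertices, the nodes and the values $y$ of the frozen state can be computed in $\mathsf{NC}$.

*Proof.* Each edge $vv'\in M$ is of one of three types.

- Both ends are in one node. Tightness gives $y(v)+y(v')>0$, so $d(v)+d(v')<2\lambda$.
- The vertex $v$ is a base and $v'$ is inner. Then $y(v)=-y(v')>0$. So $d(v)<\lambda<d(v')$ and $d(v)+d(v')\ge2\lambda$.
- Both ends are unreached. Then $d(v),d(v')\ge\lambda$.

Thus $d$ determines the label of every vertex. It also determines $y$: we have $y=\lambda-d$ on outer vertices, an inner vertex has the negative of its mate's value, and $y=0$ elsewhere.

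An edge with $y(u)+y(v)>c(uv)$ lies inside a node, because its slack is nonnegative. Conversely, every tight edge inside a node satisfies this strict inequality. So the nodes are the connected components that these edges form on the outer vertices. ∎

Now label the unreached vertices, without changing $y$. For each unreached edge of $M$, declare one end inner and make the other end a singleton node. If the edge avoids $Z$, choose its red end as the inner one. Every vertex is now inner or in a node, and invariant 2 still holds.

**Lemma 12.** No tight edge joins two inner vertices.

*Proof.* Such an edge $uv$ would lie outside $M$ and satisfy $0\le c(uv)=y(u)+y(v)\le0$. So $y(u)=y(v)=0$, which means that both vertices were unreached. Since $c(uv)=0$, their matching edges avoid $Z$. Both vertices are therefore red, and cannot be adjacent. ∎

### 5.2 Reduction to matroid parity

Define a digraph $D$ on the nodes.

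- Its sources are the nodes with exposed bases.
- It has an arc $B\to B'$, for $B\ne B'$, when a tight edge joins $B$ to the inner vertex matched to the base of $B'$.

Call $\{B,B'\}$ a *bridge* if a tight edge joins the distinct nodes $B$ and $B'$. Call a set of bridges *free* if their ends are all distinct and can be reached from sources by node-disjoint paths in $D$. This parallels the bridge structure of Micali and Vazirani [MV].

**Lemma 13.** There is a free set of $\mu(M)$ bridges. From any free set of $k$ bridges, one can construct in $\mathsf{NC}$ a family of $k$ vertex-disjoint augmenting paths of cost $\ell$.

*Proof.* Let $P$ be an augmenting path of cost $\ell=2\lambda$. For $N=M\triangle P$ we have $y(V(N))-y(V(M))=2\lambda$, so the last two terms of (4) vanish. Thus all edges of $P$ are tight, and $N$ has $(|B|-1)/2$ edges inside every node $B$.

It follows that $P\cap\delta(B)$ contains at most one edge of $M$ and at most one other edge. The ends of $P$ lie in different source nodes. So contracting the nodes turns $P$ into a simple alternating path between two sources. Moreover, $P$ contains the base of every node that it meets. Vertex-disjoint paths of cost $\ell$ therefore remain disjoint after contraction.

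Suppose the contracted path has $j$ matching edges. It then has $j$ inner vertices and $j+2$ nodes, which are paired up by its $j+1$ other edges. By Lemma 12, exactly one of these edges joins two nodes. That edge gives a bridge, and the two remaining parts give disjoint paths in $D$ from sources to its ends. This proves the first assertion.

Conversely, take a free set of bridges, and find the corresponding disjoint paths in $D$ by Fact C. Choose a tight edge for each arc and each bridge used. A path starts in, or enters, each of its nodes $B$ at the base $b$, and leaves at some vertex $v$.

Insert a cheapest even alternating $b$–$v$ path inside $G[B]$, found by Corollary 3(b). By invariant 3, it exists and costs at most $y(b)-y(v)$. For a singleton node it is empty. A tight edge from $v$ to the inner mate of the next base $b'$ costs $y(v)-y(b')$.

These bounds telescope, so the path from a source to an exit vertex $v$ costs at most $\lambda-y(v)$. For a bridge edge $uv$, joining its two paths gives an augmenting path of cost at most
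$$(\lambda-y(u))+c(uv)+(\lambda-y(v))=2\lambda=\ell.$$
Each node is used at most once, and an inner vertex is used only together with the node of its mate. So the resulting paths are simple and vertex-disjoint. ∎

*Proof of Proposition 10.* Build $D$ and its bridges using Lemma 11. By Fact D, the gammoid of $D$ has a real representation. Associate with each bridge the span of the vectors of its two ends. Free sets of bridges are then exactly the free sets of Section 4.

The rank of a set of bridges is the maximum number of disjoint paths from the sources to their ends. Fact C computes it in $\mathsf{NC}$. There are at most $n^2$ bridges, and the case of a single bridge is trivial. Apply Theorem 8 and then Lemma 13. ∎

### 5.3 Proof of Theorem 1

Start with the empty matching. While Corollary 3(c) reports that the matching is not maximum, augment along the paths given by Proposition 10. Each round is in $\mathsf{NC}$. We count the rounds by the argument of Hopcroft and Karp [HK].

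Suppose a round changes $M$ to $M'$ using $k$ paths of length $\ell=\ell(M)$. Suppose $M'$ has $j$ disjoint augmenting paths of total length $A$, and let $M''$ result from augmenting along them.

The set $M\triangle M''$ has length at most $k\ell+A$. It contains $k+j$ disjoint $M$-augmenting paths, each of length at least $\ell$. Hence $A\ge j\ell$. If $A=j\ell$, then all these paths have length exactly $\ell$, so $k+j\le\mu(M)$. Consequently
$$\ell(M')\ge\ell(M),\qquad\text{and if equality holds, then }\mu(M')\le\mu(M)-k.$$
Since $k=\Omega(\mu(M)/\log^2n)$, the integer $\ell$ keeps any one value for $O(\log^3n)$ rounds.

Let $M^*$ be a maximum matching. Each vertex meets at most two edges of $M\triangle M^*$, so this set has length at most $2|Z|$. It contains $\nu-|M|$ disjoint augmenting paths. Therefore
$$(\nu-|M|)\,\ell(M)\le2|Z|. \tag{5}$$

After $O((1+\sqrt{|Z|})\log^3n)$ rounds, either the algorithm has finished or $\ell>\sqrt{2|Z|}$. In the latter case, (5) shows that at most $\sqrt{2|Z|}$ rounds remain. This proves the bound in terms of $Z$.

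For an arbitrary graph, compute a maximal matching in $\mathsf{NC}$ [Lub], and let $Z$ be its vertex set. Then $G-Z$ has no edges and $|Z|\le2\nu$, which gives the bound in terms of $\nu$.

For the approximation, stop as soon as $\ell>4/\varepsilon$. This takes $O(\varepsilon^{-1}\log^3n)$ rounds, and (5) gives $\nu-|M|\le\varepsilon\nu$. ∎

## References

- [AV] N. Anari, V. V. Vazirani. Matching is as easy as the decision problem, in the NC model. arXiv:1901.10387.
- [AV2] N. Anari, V. V. Vazirani. Planar graph perfect matching is in NC. FOCS 2018.
- [BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao. The Brascamp–Lieb inequalities: finiteness, structure and extremals. GAFA, 2008.
- [BDWY] B. Barak, Z. Dvir, A. Wigderson, A. Yehudayoff. Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes. STOC 2011.
- [Bod] H. L. Bodlaender. NC-algorithms for graphs with small treewidth. WG 1988.
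- [CGGRT] A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, T. Thierauf. Bipartite matching is in NC. ECCC TR26-100, 2026.
- [CGS] M. Cygan, H. N. Gabow, P. Sankowski. Algorithmic applications of Baur–Strassen's theorem. JACM, 2015.
- [Edm] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. J. Res. Nat. Bur. Standards, 1965.
- [FGHP] T. Fischer, A. V. Goldberg, D. J. Haglin, S. Plotkin. Approximating matchings in parallel. IPL, 1993.
- [FGT] S. Fenner, R. Gurjar, T. Thierauf. Bipartite perfect matching is in quasi-NC. STOC 2016.
- [For] J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. JCSS, 2002.
- [Gab] H. N. Gabow. The weighted matching approach to maximum cardinality matching. Fundamenta Informaticae, 2017.
- [GG] O. Gabber, Z. Galil. Explicit constructions of linear-sized superconcentrators. JCSS, 1981.
- [GGOW] A. Garg, L. Gurvits, R. Oliveira, A. Wigderson. Algorithmic and optimization aspects of Brascamp–Lieb inequalities, via operator scaling. GAFA, 2018.
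- [GLSS] A. Garg, Y. T. Lee, Z. Song, N. Srivastava. A matrix expander Chernoff bound. STOC 2018.
- [GPV] A. V. Goldberg, S. Plotkin, P. Vaidya. Sublinear-time parallel algorithms for matching and related problems. FOCS 1988.
- [HK] J. Hopcroft, R. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. SICOMP, 1973.
- [KS] S. Kopparty, S. Saraf. On the CGGRT criterion for detecting bipartite perfect matchings in NC. arXiv:2607.15554.
- [KUW] R. Karp, E. Upfal, A. Wigderson. Constructing a perfect matching is in Random NC. Combinatorica, 1986.
- [KVV] D. Kozen, U. Vazirani, V. Vazirani. NC algorithms for comparability graphs, interval graphs, and testing for unique perfect matching. FSTTCS 1985.
- [Lin] B. Lindström. On the vector representations of induced matroids. Bull. London Math. Soc., 1973.
- [Lub] M. Luby. A simple parallel algorithm for the maximal independent set problem. SICOMP, 1986.
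- [Mas] J. H. Mason. On a class of matroids arising from paths in graphs. Proc. London Math. Soc., 1972.
- [MV] S. Micali, V. Vazirani. An $O(\sqrt{|V|}\,|E|)$ algorithm for finding maximum matching in general graphs. FOCS 1980.
- [MVV] K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. Combinatorica, 1987.
- [OAI] OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, 2026.
- [San] P. Sankowski. NC algorithms for weighted planar perfect matching and related problems. ICALP 2018.
- [Sch] A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency.* Springer, 2003.
- [ST] O. Svensson, J. Tarnawski. The matching problem in general graphs is in quasi-NC. FOCS 2017.
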